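\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{question*}{Question}
\newtheorem{remark}[thm]{Remark}

\def\bbz{\mathbb{Z}}
\def\bbh{\mathbb{H}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cX{\mathcal{X}}
\def\cU{\mathcal{U}}
\def\vare{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\name}{name}
\DeclareMathOperator{\Haar}{Haar}

\begin{document}

\title[Almost good hyperbolic codes]{Almost good quantum codes\\ from 4-dimensional arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
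We show that every closed arithmetic hyperbolic $4$-manifold has finite covers, of volume $V\to\infty$, whose $2$-dimensional $\bbz_2$-systole is at least $V/(\log V)^C$. The associated homological quantum codes are LDPC, with constant rate and distance at least $n/(\log n)^C$. Up to the logarithmic factor, hyperbolic $4$-manifolds therefore give good quantum codes. The bound holds for the genus of every incompressible surface, and in this form it also holds for suitable covers of any closed hyperbolic $3$-manifold.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to construct quantum error correcting codes of constant rate and almost linear distance from the finite covers of one arithmetic hyperbolic $4$-manifold.

Let $X$ be a triangulation of a closed $4$-manifold $M$. Its \emph{homological code} is the CSS code given by the $2$-boundaries and the $2$-coboundaries of $X$ with coefficients in $\bbz_2$. The length $n$ of the code is the number of triangles, and its dimension is $k=\dim H_2(M,\bbz_2)$. Its distance $d$ is the least weight of a $2$-cycle or $2$-cocycle that represents a non-zero class. We call it an $[[n,k,d]]$ code. If $X$ runs over the covers of a fixed triangulation, then each check involves boundedly many qubits and each qubit is in boundedly many checks, so the codes are LDPC. A family is \emph{good} if $k$ and $d$ are both proportional to $n$.

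Guth and Lubotzky \cite{GL} studied these codes for the congruence covers of an arithmetic hyperbolic $4$-manifold. They showed that $k$ is proportional to $n$ and that $d\ge n^\vare$, and Murillo \cite{Mu} obtained the exponent $0.2$. Totally geodesic surfaces limit that construction to the exponent $0.3$ \cite{GL}. Related hyperbolic codes with polynomial distance appear in \cite{LL,HY}.

Good LDPC quantum codes have since been found by algebraic and combinatorial methods \cite{PK2,LZ}. Freedman and Hastings \cite{FH} converted the almost linear distance codes of \cite{PK1} into simply connected $11$-manifolds with almost linear systoles. These results leave open the geometric problem behind \cite{GL}.

\begin{question*}
How large can the $2$-dimensional $\bbz_2$-systole of a closed hyperbolic $4$-manifold be, compared with its volume? Can the homological codes of such manifolds be good?
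\end{question*}

We answer this up to a power of the logarithm.

\begin{thm}\label{codes}
Let $M_0$ be a closed arithmetic hyperbolic $4$-manifold with a smooth triangulation. There are $c,C>0$ and a sequence of finite covers of $M_0$ whose homological codes are LDPC $[[n,k,d]]$ codes with $n\to\infty$ and
$$k\ge cn,\qquad d\ge \frac{n}{(\log n)^C}.$$
\end{thm}

The geometric form of the result is as follows.

\begin{thm}\label{systole}
Let $M_0$ be a closed arithmetic hyperbolic $4$-manifold. There are a constant $C$ and connected finite covers $M_j\to M_0$, of volume $V_j\to\infty$, with the following properties.

1. $\dim H_2(M_j,\bbz_2)\ge \frac{3}{4\pi^2}V_j-2$.

2. A mod $2$ $2$-cycle in $M_j$ of area less than $V_j/(\log V_j)^C$ is a boundary.
\end{thm}

Every class has a representative of area $O(V_j)$ in the $2$-skeleton, so the power of $V_j$ is the best possible. In particular the systolic ratio, the square of the systole divided by the volume, is $V_j^{1-o(1)}$.

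Both theorems come from a statement about surfaces. Let $\Sigma$ be a closed connected surface with $\chi(\Sigma)\le0$, orientable or not. Call a map $\Sigma\to M$ \emph{incompressible} if no non-contractible simple closed curve in $\Sigma$ becomes contractible in $M$. Every $\pi_1$-injective map is incompressible. Call $M_0$ \emph{cubulated} if a finite index subgroup of $\pi_1M_0$ acts properly and cocompactly on a CAT(0) cube complex. Closed arithmetic hyperbolic $4$-manifolds are defined by quadratic forms, and so are cubulated \cite{BHW,HW2}. So are all closed hyperbolic $3$-manifolds \cite{KM,BW}.

\begin{thm}\label{genus}
Let $M_0$ be a closed cubulated hyperbolic manifold of dimension $D\in\{3,4\}$. There are a constant $C$ and connected finite covers $M_j\to M_0$, of volume $V_j\to\infty$, such that every incompressible surface $\Sigma\to M_j$ satisfies
$$\dim H_1(\Sigma,\bbz_2)\ge V_j/(\log V_j)^C.$$
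\end{thm}

For comparison, Belolipetsky \cite{Be} showed that surface subgroups in congruence covers of an arithmetic hyperbolic $3$-manifold have genus at least $V^{1/3-o(1)}$, and that for those covers the exponent cannot in general exceed $1/2$.

Fr\k{a}czyk and Lowe \cite{FL} recently proved linear lower bounds for cycles of small codimension in octonionic and higher rank locally symmetric spaces. They compare the growth of a minimal submanifold with the decay of matrix coefficients. Such a comparison is not available for surfaces in $\bbh^4$. A plane grows like $e^r$, which is less than the square root of the ambient growth $e^{3r}$.

Our main ingredient is a \emph{free} convex cocompact group whose limit set in $S^3$ has Hausdorff dimension greater than $2$. It gives a periodic forest in $\bbh^4$, whose trees are large in one sense and small in another. Because the dimension exceeds $2$, every incompressible surface runs close to many branching subgraphs of the forest. Because the limit sets are Cantor sets, the surface must also pass between trees that are far apart. We call such a passage a bridge.

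We then build a cover with deck group contained in $\bbz_2^m$ over a base of volume $m^{O(1)}$. In this cover each tree meets boundedly many sheets, while the bridges that leave a branching subgraph move between sheets like the edges of an expander. The surface is then forced to visit a fixed proportion of the $2^m$ sheets. Abelian covers of a base of logarithmic size were used for almost linear distance in \cite{PK1}, and the last step is in the spirit of expander codes \cite{SS}.

Section 2 reduces the three theorems to one estimate for closed subsets of $M$. Section 3 constructs the forest, and Section 4 finds the bridges. Section 5 constructs the base of the abelian cover. In Section 6 we choose the cover at random and finish the proof. The letters $c$ and $C$ denote positive constants that may change from line to line and never depend on the cover.

\section{Codes, systoles and surfaces}

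A continuum is a non-empty compact connected set. Call a continuum in a metric sphere $S(x,r)$ \emph{wide} if it is not contained in an open hemisphere. Its angular diameter is then at least $\pi/2$.

\begin{definition*}
Let $M$ be a closed hyperbolic manifold and $1\le R<\inj(M)$. A non-empty closed set $Z\subset M$ is \emph{$R$-full} if $Z\cap S(x,r)$ contains a wide continuum for all $x\in Z$ and $0<r\le R$. A \emph{net} in $Z$ is a largest subset with pairwise distances at least $1$. We write $\|Z\|$ for its cardinality.
\end{definition*}

Sections 3--6 are devoted to the following estimate.

\begin{thm}\label{full}
Let $M_0$ be as in Theorem \ref{genus}. There are constants $R,C\ge1$ and connected finite covers $M_j\to M_0$, of volume $V_j\to\infty$ and injectivity radius greater than $R$, in which every $R$-full set satisfies $\|Z\|\ge V_j/(\log V_j)^C$.
\end{thm}

It applies to surfaces through the next proposition, which uses the straightened surfaces familiar from Kleinian groups (cf.\ \cite{Ca}). Put $b(\Sigma)=\dim H_1(\Sigma,\bbz_2)$.

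\begin{prop}\label{straight}
If $f:\Sigma\to M$ is incompressible and $1\le R<\inj(M)$, then $M$ contains an $R$-full set $Z$ with $\|Z\|\le16\pi\, b(\Sigma)$.
\end{prop}

\begin{proof}
Choose a one-vertex triangulation of $\Sigma$. It has $2b(\Sigma)-2$ triangles. Its edges are non-contractible simple loops, so they map to non-trivial elements of $\pi_1M$. We replace $f$ by a homotopic map, described by its equivariant lift $\tilde f:\tilde\Sigma\to\bbh^D$. Send the base vertex to a point on the axis of one of these elements, and extend over each triangle projectively in the hyperboloid model.

The three vertices of a triangle have distinct images. Together with the choice of the base vertex, this shows that every point of $\tilde\Sigma$ is interior to an arc that maps injectively to a geodesic. Hence, for every $y\in\bbh^D$, the function $\dist(y,\tilde f(\cdot))$ has no local maximum.

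Let $Z=f(\Sigma)$ and $x=f(p)$. For almost every $r\le R$ the set $\{\dist(x,f(\cdot))\le r\}$ is a subsurface, by Sard's theorem on triangles and edges. Let $U$ be its component containing $p$. Since $U$ maps into a ball, $U\ne\Sigma$, and by incompressibility each boundary circle of $U$ bounds a disc in $\Sigma$. One of these discs, say $P$, contains $U$. Otherwise $\Sigma$ would be $U$ with discs attached, and $f$ would be trivial on $\pi_1$.

Lift $f|_P$ to $\bbh^D$, sending $p$ to $\tilde x$. The circle $\partial P\subset U$ maps into $S(\tilde x,r)$. If its image were in an open hemisphere, it would lie in a large closed ball that misses $\tilde x$. The distance from the center of that ball would then have an interior maximum on $P$, which is impossible. So the image of $\partial P$ is wide. Taking Hausdorff limits gives wide continua for the remaining values of $r$.

A wide continuum in $S(x,r)$ has length at least $r$. By the coarea inequality, $Z$ has area at least $1/8$ in the open ball of radius $1/2$ about each net point. These balls are disjoint, and each triangle has area less than $\pi$.
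\end{proof}

\begin{proof}[Proof of Theorems \ref{codes}, \ref{systole} and \ref{genus}, given Theorem \ref{full}]
Theorem \ref{genus} follows from Proposition \ref{straight}. Here and below, constant factors are absorbed by increasing $C$.

Now let $D=4$ and $M=M_j$, with the triangulation pulled back from $M_0$. Its number $n$ of triangles is proportional to $V_j$. As in \cite{GL}, the Gauss--Bonnet--Chern formula gives $\dim H_2(M,\bbz_2)\ge\chi(M)-2=\frac3{4\pi^2}V_j-2$.

Take a non-trivial simplicial $2$-cycle with $w$ triangles. Gluing these in pairs along edges gives a closed surface. One of its components $\Sigma$ represents a non-zero class and has $b(\Sigma)\le3w/2$.

Among all connected surfaces representing non-zero classes, take one with $b$ least. It is not a sphere or a projective plane, since $M$ is aspherical and $\pi_1M$ is torsion-free. Suppose that a non-contractible simple closed curve on it is contractible in $M$. Cut along the curve and cap off. This adds a singular disc twice, so the mod $2$ class is unchanged, while every resulting component has smaller $b$. This is a contradiction, so the surface is incompressible. Theorem \ref{genus} now gives $w\ge V_j/(\log V_j)^C$.

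A non-trivial $2$-cocycle of weight $w$ is Poincar\'e dual to a non-trivial $2$-cycle of weight $O(w)$ in the barycentric subdivision, so the same bound holds for it. This proves Theorem \ref{codes}. By the Federer--Fleming deformation, a Lipschitz $2$-cycle of area $a$ is homologous to a simplicial cycle of weight $O(a)$, with a constant depending only on the triangulated manifold $M_0$ (see \cite[Section 1.1]{FH}). This proves Theorem \ref{systole}.
\end{proof}

From now on $G$ is the group of orientation-preserving isometries of $\bbh^D$. After passing to a finite cover we have $M_0=\Gamma\backslash\bbh^D$, where $\Gamma<G$ acts freely and cocompactly on a locally finite CAT(0) cube complex. We use the ball model with center $o$, and write $|x-y|$ for Euclidean distance in the closed ball.

\section{Free groups with large limit sets}

\subsection{The free group}

\begin{lemma}\label{free}
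For $D\in\{3,4\}$ there is a finitely generated free convex cocompact group $B<G$ with critical exponent $\delta>D-2$.
\end{lemma}

\begin{proof}
If $D=3$, let $\Lambda$ be the fundamental group of a closed orientable hyperbolic surface, with any surjection $\Lambda\to\bbz^2$. If $D=4$, let $\Lambda$ be the fundamental group of a closed orientable hyperbolic $3$-manifold that fibers over the circle and has $b_1\ge2$. In this case choose a surjection $\Lambda\to\bbz^2$ whose first coordinate is the fibration.

In both cases the kernel $\Lambda'$ has infinite index in a surface group, so it is free. Its finitely generated subgroups are convex cocompact. For $D=4$ this is the theorem of Scott and Swarup \cite{ScS} that finitely generated subgroups of infinite index in the fiber group are geometrically finite.

The manifold $\Lambda'\backslash\bbh^{D-1}$ has quadratic volume growth, so it has no positive Green's function \cite{CY}. The Green's function of $\bbh^{D-1}$ decays like $e^{-(D-2)r}$. Therefore (see also \cite{Re})
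$$\sum_{\lambda\in\Lambda'}e^{-(D-2)\dist(o,\lambda o)}=\infty.$$

Let $\Lambda$ act on $\bbh^D\supset\bbh^{D-1}$. Choose two disjoint closed round balls inside a fundamental domain for its action on the domain of discontinuity. Let $\gamma\in G$ map the exterior of the first onto the interior of the second. By Klein's combination theorem, $\langle\Lambda,\gamma\rangle=\Lambda*\langle\gamma\rangle$ is convex cocompact. By the divergence above, there are a finite set $F\subset\Lambda'$ and $\delta'>D-2$ with
$$\sum_{\lambda\in F}e^{-\delta'\dist(o,\lambda\gamma o)}>1.$$
The group $B=\langle F\rangle*\langle\gamma\rangle$ is free. It is undistorted in $\Lambda*\langle\gamma\rangle$, and hence convex cocompact. The products $\lambda_1\gamma\cdots\lambda_j\gamma$ with $\lambda_i\in F$ are distinct. By the triangle inequality the Poincar\'e series of $B$ diverges at $\delta'$, as in \cite{DOP}.
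\end{proof}

Fix $B$ and a free basis. The basis elements and their inverses are the \emph{letters}, and $p$ denotes their number. We identify the limit set of $B$ with the infinite reduced words. The cylinder $[w]$ of words that begin with $w$ has diameter at most $Ce^{-\dist(o,wo)}$. The limit set carries the Patterson--Sullivan probability measure $\sigma$, which gives every ball of radius $\alpha$ mass at most $C\alpha^\delta$ \cite{Su}.

\subsection{Forks}

Let $C_0$ be the constant of the next lemma. Call $f\in G$ a \emph{$(K,\ell)$-fork} of a closed set $E\subset\bbh^D$ if there are three letters such that each of them begins at least $K$ reduced words $w$ of length at most $\ell$ with $\dist(fwo,E)\le C_0$.

\begin{lemma}\label{forks}
There are $c_0,C_0>0$ such that for every $K$ there are $r$ and $\ell$ with the following property. If $E\subset S(x,r)$ is a wide continuum, then the $(K,\ell)$-forks $f$ of $E$ with $\dist(fo,x)\le C_0$ have Haar measure at least $c_0$.
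\end{lemma}

It is essential that $c_0$ does not depend on $K$. The proof is a finite scale version of the intersection theorems of Kahane and Mattila (see \cite[Chapter 13]{Ma}).

\begin{proof}
We may take $x=o$. Put $\vare=e^{-r}$ and $a=D-1$. The radial projection of $E$ to the sphere at infinity is a continuum of diameter at least $1$. The distance from a suitable point of it therefore takes every value in $[0,1]$. Lifting Lebesgue measure by a Borel section, we get a probability measure $\mu$ on it that gives each ball of radius $\alpha$ mass at most $2\alpha$.

Let $\Omega=\{f\in G:\dist(o,fo)\le1\}$. For points $\zeta,\zeta',\xi,\xi'$ at infinity put $\alpha=\alpha(\zeta,\zeta')=\max(|\zeta-\zeta'|,\vare)$. Then
\begin{align}
\Haar\{f\in\Omega:|f\zeta-\xi|\le\vare\}&\asymp\vare^a,\label{one}\\
\Haar\{f\in\Omega:|f\zeta-\xi|\le\vare,\ |f\zeta'-\xi'|\le\vare\}&\le C\vare^{2a}\alpha^{-a}.\label{two}
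\end{align}
The second set is empty unless $|\xi-\xi'|\le C\alpha$, because elements of $\Omega$ are uniformly Lipschitz on the sphere.

Estimate \eqref{one} follows from rotation invariance, and it gives \eqref{two} when $\alpha=\vare$. Otherwise write a random $f\in\Omega$ as $f_1f_2$, where $f_1$ is a uniform rotation and $f_2$ is independent of it and fixes $\zeta$. The first condition in \eqref{two} involves only $f_1$. In stereographic coordinates with $\zeta=\infty$, the map $f_2$ is a random similarity with a bounded, compactly supported density, and $1+|\zeta'|\asymp1/\alpha$. Thus $f_2\zeta'$ has Lebesgue density $O(\alpha^a)$ and lies within $O(1/\alpha)$ of the origin. Its spherical density is therefore $O(\alpha^{-a})$, which proves \eqref{two}.

Choose $s>0$ with $s+D-2<\delta$. Define a measure on the limit set, and its energy, by
$$d\nu_f(\zeta)=\vare^{-a}\mu\{\xi:|f\zeta-\xi|\le\vare\}\,d\sigma(\zeta),\qquad I(f)=\iint\alpha^{-s}\,d\nu_f\,d\nu_f .$$
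Write $|\nu_f|$ for the total mass. By \eqref{one} and \eqref{two},
$$\int_\Omega|\nu_f|\,df\ge c,\qquad \int_\Omega I(f)\,df\le C\iint\alpha^{1-a-s}\,d\sigma\,d\sigma\le C.$$
Also $|\nu_f|^2\le2^sI(f)$. The Paley--Zygmund and Markov inequalities give a set of $f\in\Omega$, of measure at least $c$, on which $|\nu_f|\ge c$ and $I(f)\le C$. For such $f$ and every Borel set $A$,
\begin{equation}\label{spread}
\nu_f(A)\le C\max(\diam A,\vare)^{s/2}.
\end{equation}
None of these constants depends on $r$ or $E$.

Fix $j$ so large that, for all large $r$, each cylinder of depth $j$ has mass at most $|\nu_f|/6$. Then three of these cylinders have mass at least a constant $c'>0$. Let $w_0$ be the median of the three corresponding words in the Cayley tree of $B$. It has length less than $j$, and the three cylinders lie in different branches at $w_0$.

For $\nu_f$-almost every $\zeta$, the ray from $fo$ to $f\zeta$ passes within a bounded distance of $E$. So $\zeta$ has a prefix $w$ with $\dist(fwo,E)\le C$ and $\dist(o,wo)=r+O(1)$. By \eqref{spread}, $\nu_f([w])\le C\vare^{s/2}$. If $r$ is large in terms of $K$, each of the three cylinders therefore supplies at least $K$ such words, of length between $j$ and $Cr$. Hence $fw_0$ is a $(K,\ell)$-fork with $\ell=\lceil Cr\rceil+j$. There are boundedly many choices of $w_0$, and Haar measure is right invariant, so the lemma follows.
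\end{proof}

\subsection{A periodic forest}

The group $B$ need not lie in $\Gamma$. We make its translates periodic by Bowen's construction \cite{Bo}, keeping track of their distribution.

\begin{lemma}\label{periodic}
Let $\cU$ be a neighborhood of $1\in G$. There are a number $N_0$, a $\Gamma$-invariant Borel partition of $G$ into cells $Q$ with $Q^{-1}Q\subset\cU$, and a set of vertices with the following structure.

1. $\Gamma$ acts freely on the left on the vertices, with finitely many orbits, and $B$ acts on the right. The actions commute.

2. There is a $\Gamma$-equivariant map $v\mapsto Q_v$ from vertices to cells. Each cell $Q$ has between $\frac12N_0\Haar(Q)$ and $2N_0\Haar(Q)$ preimages.

3. $Q_vb$ meets $Q_{vb}$ for every vertex $v$ and letter $b$.
\end{lemma}

\begin{proof}
Cut a relatively compact fundamental domain for $\Gamma$ in $G$ into finitely many small sets $Q_i$ of measure $m_i>0$. The cells are the sets $\gamma Q_i$. For a basis element $b$ put $m(b,i,\gamma,j)=\Haar(Q_ib\cap\gamma Q_j)$. Only finitely many of these numbers are non-zero. Since $G$ is unimodular,
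$$\sum_{\gamma,j}m(b,i,\gamma,j)=m_i,\qquad\sum_{i,\gamma}m(b,i,\gamma,j)=m_j.$$
These homogeneous equations have integer coefficients. By rational approximation they have a non-negative integer solution $m'$ with the same support, such that $m_i'/m_i\in[N_0/2,2N_0]$ for some $N_0$.

Place $m'_i$ vertices over each cell $\gamma Q_i$. The equations let us define a $\Gamma$-equivariant permutation $v\mapsto vb$ that sends $m'(b,i,\gamma,j)$ of the vertices over $Q_i$ to vertices over $\gamma Q_j$. As $B$ is free, these permutations define an action.
\end{proof}

Let $\cF$ be the graph with an edge from $v$ to $vb$ for each vertex $v$ and basis element $b$. Choose $f_v\in Q_v$ equivariantly, and call $\bar v=f_vo$ the \emph{position} of $v$. We have $f_{vb}\in f_v\,\cU b\,\cU$ for every letter $b$. Given $\ell$, a small enough $\cU$ therefore ensures that
\begin{equation}\label{shadow}
\dist(\overline{vw},fwo)\le1\quad\text{whenever } f\in Q_v\text{ and } w\text{ has length at most }\ell .
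\end{equation}
The orbit map of $B$ is a quasi-isometric embedding, and being a quasigeodesic in $\bbh^D$ is a local property \cite[Chapter 3]{CDP}. So for small $\cU$ the reduced paths in $\cF$ give uniform quasigeodesics. Then $\cF$ is a forest, and we call its components \emph{trees}. The trees are uniformly quasi-isometrically embedded, and their limit sets are Cantor sets. The stabilizer of a tree acts on it cocompactly, so it is quasiconvex in $\Gamma$.

For a finite cover $M\to M_0$ put $\cF_M=\pi_1M\backslash\cF$. Call a graph \emph{$t_0$-branching} if, for every $t\ge1$, each vertex is the start of at least $2^{t/t_0}$ reduced paths of length $t$. We write $|\cG|$ for the number of vertices of a graph $\cG$.

\begin{prop}\label{branch}
One can choose $\cF$ and constants $R_1,t_0,c_1,C_1$ so that the following holds. If $Z$ is an $R_1$-full set in a finite cover $M$, then $\cF_M$ has a $t_0$-branching subgraph $\cG$, with all vertices within distance $C_1$ of $Z$, such that
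$$c_1\|Z\|\le|\cG|\le C_1\|Z\|.$$
\end{prop}

\begin{proof}
Given $K$, take $r,\ell$ from Lemma \ref{forks}, then $\cU$ and $\cF$ as above, and then $R_1$ large. In particular $\cF_M$ has girth greater than $4\ell$. Let $F$ be the set of vertices of $\cF_M$ whose cell contains a $(K,\ell)$-fork of the preimage of $Z$ in $\bbh^D$. Let $S$ be the set of vertices within distance $C_0+1$ of $Z$.

Apply Lemma \ref{forks} at each point of a net in $Z$. The resulting sets of forks have bounded overlap in $\pi_1M\backslash G$, so $|F|\ge cN_0\|Z\|$. The cells of the vertices in $S$ lie over the $(C_0+2)$-neighborhood of $Z$, so $|S|\le CN_0\|Z\|$. Neither constant depends on $K$ or $\cU$. We may thus fix $K$ at the outset so that $|S|\le K|F|/2$.

We now count in the manner of Burton and Keane \cite{BK}. By \eqref{shadow}, at each $v\in F$ we can select three branches, each containing $K$ vertices of $S$ within $\ell$ steps of $v$. Call a selected branch \emph{live} if it contains a vertex of $F$ within $2\ell$ steps of $v$, and \emph{dead} otherwise.

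Different dead branches have disjoint sets of $K$ vertices. Indeed, in a tree, if a branch at $v$ and a branch at $v'\ne v$ share a vertex, then the first contains $v'$ or the second contains $v$. So there are at most $|S|/K\le|F|/2$ dead branches.

For each live branch choose a reduced path of length at most $2\ell$ into it that ends in $F$. Let $\cG_0$ be the union of $F$ and these paths. Then $|\cG_0|\le7\ell|F|$. Vertices outside $F$ have degree at least $2$ in $\cG_0$, so
$$2\big(e(\cG_0)-|\cG_0|\big)=\sum_v(\deg v-2)\ge|F|/2,$$
where $e$ counts edges.

Put $\eta=1/(56\ell)$, and let $\cG\subset\cG_0$ maximize $e(\cG)-(1+\eta)|\cG|$. The maximum is at least $|F|/8$, so $|\cG|\ge|F|/(4p)$. The graph $\cG$ has no vertex of degree at most $1$, and no cycle consisting of vertices of degree $2$. It also has no path of more than $1/\eta$ vertices of degree $2$. In each case, deleting those vertices would increase the quantity. Hence $\cG$ is $t_0$-branching with $t_0=56\ell+1$. Its vertices lie within $3\ell$ steps of $S$, which gives the remaining bounds.
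\end{proof}

We fix this forest for the rest of the paper.

\section{Bridges}

Let $\cX$ be the cube complex on which $\Gamma$ acts, with the edge metric on its vertices. We use the standard properties of hyperplanes \cite{Sa,HW1}. A geodesic crosses exactly the hyperplanes that separate its endpoints, once each. When measuring distances we identify a hyperplane with the set of endpoints of the edges dual to it. This set is convex, and its stabilizer acts on it cocompactly and is quasiconvex.

Fix an equivariant map $\pi:\cF\to\cX$ taking vertices to vertices and edges to edge paths. A tree $Y$ \emph{crosses} a hyperplane if $\pi(Y)$ contains an edge dual to it.

\begin{definition*}
Two hyperplanes are \emph{linked} if they are equal, or cross, or are crossed by a common tree. A hyperplane $H$ is \emph{remote} from a tree $Y$ if the set $E(H,Y)$ of hyperplanes crossed by $Y$ and linked with $H$ is finite.

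A \emph{bridge} is a triple $(v,v',H)$, where $v,v'$ are vertices of $\cF$ and $H$ is a hyperplane that separates $\pi v$ from $\pi v'$ and is remote from the trees of both $v$ and $v'$. We call $v$ and $v'$ its left and right ends, and $\dist(\pi v,\pi v')$ its length. A bridge in a cover $M$ is a $\pi_1M$-orbit of bridges.
\end{definition*}

For a vertex $v$, consider the positions of all $v'$ such that there is no bridge $(v,v',H)$. Let $K_v$ be the closure of this set in the closed ball.

\begin{lemma}\label{escape}
The intersection of $K_v$ with the sphere at infinity is totally disconnected.
\end{lemma}

\begin{proof}
A compact set covered by countably many Cantor sets is totally disconnected, by the sum theorem of dimension theory. It is therefore enough to take a point $\xi$ at infinity that is in the limit set of no tree, and show that $\xi\notin K_v$.

Map the vertices of $\cX$ to $\bbh^D$ by an equivariant quasi-isometry. In this proof we regard hyperplanes, and the sets $\pi(Y)$, as subsets of the closed ball by taking the closures of their images. They form a locally finite family of uniformly quasiconvex sets. Hence, for each $\vare>0$,
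\begin{equation}\label{null}
\text{only finitely many of them have Euclidean diameter at least }\vare .
\end{equation}
Since $\xi$ belongs to no tree, it follows that a tree which comes close enough to $\xi$ lies entirely in a prescribed neighborhood of $\xi$.

Take a geodesic ray in $\cX$ from $\pi v$ to $\xi$, crossing hyperplanes $H_1,H_2,\dots$. Let $U_i$ be the closure of the union of $H_i$ and all trees that cross it. By \eqref{null} the sets $H_i$ converge to $\xi$, and hence so do the $U_i$. A hyperplane that contains $\xi$ lies within a uniform distance of every point in a tail of the ray, so there are only finitely many such hyperplanes. We may thus fix $i$ so that $\xi\notin H_i$ and $U_i$ is disjoint from the tree of $v$. Then $\xi\notin U_i$, since trees near $\xi$ cannot reach $H_i$.

Suppose $\bar v'$ is close enough to $\xi$. Then the tree of $v'$ is disjoint from $U_i$. A geodesic from $\pi v'$ to a far point of the ray stays near $\xi$, so it misses $H_i$. Thus $H_i$ separates $\pi v$ from $\pi v'$.

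Every hyperplane linked with $H_i$ meets $U_i$. By \eqref{null}, only finitely many hyperplanes meet both of two disjoint compact sets. So $H_i$ is remote from both trees, and $(v,v',H_i)$ is a bridge.
\end{proof}

\begin{prop}\label{bridges}
There are constants $R\ge R_1$ and $L$ with the following property. If $Z\subset M$ is $R$-full and $\cG$ is as in Proposition \ref{branch}, then $M$ has at least $|\cG|/4$ bridges of length at most $L$ with both ends in $\cG$.
\end{prop}

\begin{proof}
Let $v$ be one of finitely many representatives of the $\Gamma$-orbits of vertices, and let $\dist(x,\bar v)\le C_1$. Let $E\subset S(x,r)$ be a wide continuum. For large $r$ it lies near the sphere at infinity and has Euclidean diameter at least a constant $c$.

There is $\vare\in(0,c/2)$ such that, for all large $r$, every such $E$ has a point at Euclidean distance at least $2\vare$ from $K_v$. Otherwise a Hausdorff limit of these continua would contradict Lemma \ref{escape}. Now fix an integer $j$. Since $E$ is connected, for large $r$ it contains $j$ points $z$, at pairwise hyperbolic distances greater than $2$, whose Euclidean distance from $K_v$ is at least $\vare$. For such a point, the formula for distance in the ball model gives
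\begin{equation}\label{away}
\dist(z,y)\ge r+\dist(\bar v,y)-C_2\qquad\text{for all } y\in K_v\cap\bbh^D,
\end{equation}
where $C_2$ does not depend on $j$ or $r$. Translating by $\Gamma$, we obtain $j$ points satisfying \eqref{away} for every vertex $v$ and every such $x$ and $E$.

Take $R$ and $L$ large in terms of $r$. Let $S$ be a set of vertices of $\cG$ that does not contain both ends of any bridge of length at most $L$. For each $v\in S$ choose $x\in Z$ within distance $C_1$ of $\bar v$, and a wide continuum $E\subset Z\cap S(x,r)$. Move each of the $j$ points found above by at most $1$ to a fixed net in $Z$. This assigns $j$ distinct net points to $v$.

Suppose a net point is assigned to both $v$ and $v'$. For suitable lifts, one of the points $z$ chosen for $v$ has $\dist(z,\bar v')\le r+C_1+2$. Then $\dist(\pi v,\pi v')\le L$, so there is no bridge $(v,v',H)$, and $\bar v'\in K_v$. By \eqref{away}, $\dist(\bar v,\bar v')\le C_1+C_2+2$.

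So each net point is assigned to at most $C_3$ vertices, with $C_3$ independent of $j$. Hence $j|S|\le C_3\|Z\|$. Choosing $j>2C_3/c_1$ gives $|S|<|\cG|/2$. We can therefore keep selecting a bridge and deleting its two ends until fewer than half of the vertices of $\cG$ remain.
\end{proof}

Fix $R$ and $L$, with $L$ an integer. Call a bridge \emph{short} if its length is at most $L$. There are finitely many $\Gamma$-orbits of short bridges.

\section{Covers of polynomial size}

In this section we give names to the hyperplanes. A tree should see only boundedly many names, while nearby bridges that leave it should have different names. We use the following theorem.

\begin{thm}[Agol, Haglund--Wise, Minasyan]\label{separable}
If $P_1,\dots,P_j$ are quasiconvex subgroups of $\Gamma$ and $g_0,\dots,g_j\in\Gamma$, then $g_0P_1g_1\cdots P_jg_j$ is closed in the profinite topology.
\end{thm}

Indeed, cubulated hyperbolic groups are virtually special \cite{Ag}, so their quasiconvex subgroups are separable \cite{HW1}. In a hyperbolic group with this property, finite products of quasiconvex subgroups are separable \cite[Theorem 1.1]{Mi}. We use the theorem in this form: a finite union of such products that does not contain $1$ is disjoint from some normal subgroup of finite index.

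\begin{prop}\label{names}
There are a normal subgroup $\Gamma_1\subset\Gamma$ of finite index, with $\inj(\Gamma_1\backslash\bbh^D)>R$, and constants $n_1,C$ with the following property. Call the $\Gamma_1$-orbit of a hyperplane its \emph{color}. For every integer $s\ge1$ there are a subgroup $\Gamma_2\subset\Gamma_1$ of index at most $C^s$ and a $\Gamma_2$-invariant function $\name$ on the set of hyperplanes, such that:

(a) Hyperplanes of different colors have different names. The hyperplanes that separate the two ends of a short bridge have pairwise different colors.

(b) The hyperplanes crossed by one tree have at most $n_1$ names in all.

(c) Let $(v,v',H)$ be a short bridge, and let $Y$ be the tree of $v$ or of $v'$. If $\gamma\in\Gamma_1\setminus\{1\}$ takes some vertex of $Y$ to a vertex of $Y$ at most $s$ steps away, then $\name(\gamma H)\ne\name(H)$.
\end{prop}

The proof reads paths as words in a right-angled Coxeter group, as in \cite{HW1}, and deletes the unwanted letters. It is related to the control of wall projections in \cite{HW2}.

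\begin{proof}
\emph{Step 1: geodesics leaving a hyperplane.} Choose an integer $k$ larger than $|E(H,Y)|$ for all $H$ and $Y$ as in (c). Let triangles in $\cX$ be $\delta_0$-slim, with $\delta_0$ an integer, and put $\rho=\max(L,2\delta_0+k+1)$. We claim the following.

\smallskip
$(*)$ \emph{Suppose a geodesic starts in a hyperplane $J$, does not cross $J$, and ends at distance more than $\rho$ from $J$. Then it crosses $k$ hyperplanes that do not cross $J$ and lie within distance $\rho$ of $J$ and of each other.}
\smallskip

Let $x_0,x_1,\dots$ be its vertices. Then $\dist(x_i,J)$ is the number of hyperplanes crossed up to time $i$ that do not cross $J$. Let $i$ and $i'$ be the first times at which this number equals $\delta_0+1$ and $\delta_0+k+1$. Let $y\in J$ be nearest to $x_{i'}$. A geodesic $[x_0,y]$ lies in $J$, so $x_i$ is within $\delta_0$ of $[y,x_{i'}]$. Hence $i'-i\le2\delta_0+k+1$, and $(*)$ follows.

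\smallskip
\emph{Step 2: the subgroup $\Gamma_1$.} There is a normal subgroup $\Gamma'$ of finite index such that, whenever $\dist(J,J')\le\rho$ and $\gamma\in\Gamma'$:

(i) $\gamma J'=J$ only if $J'=J$;

(ii) $\gamma J'$ crosses $J$ only if $J'$ crosses $J$.

\noindent Indeed, there are finitely many orbits of such pairs. For each pair the forbidden $\gamma$ form finitely many double cosets $\Stab(J)g\Stab(J')$, none of which contains $1$.

Next we find a subgroup $\Gamma_1\subset\Gamma'$, normal and of finite index in $\Gamma$, such that for all $H$ and $Y$ as in (c):

(iii) a hyperplane that is crossed by $Y$ and linked with a $\Gamma_1$-translate of $H$ belongs to $\Gamma'E(H,Y)$.

\noindent By normality it is enough to treat finitely many pairs $(H,Y)$. Let $P=\Gamma'\cap\Stab(Y)$. The hyperplanes crossed by $Y$ form finitely many orbits $PJ$. Consider one that is disjoint from $E(H,Y)$, and let $\Pi_J$ be the set of $\gamma\in\Gamma$ for which $\gamma H$ is linked with $J$. By cocompactness of the stabilizers, $\Pi_J$ is a finite union of sets of the forms
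$$\Stab(J)\,g\Stab(H)\quad\text{and}\quad\Stab(J)\,g\Stab(Y')\,g'\Stab(H),$$
with $Y'$ a tree. No member of $PJ$ is linked with $H$, so $1\notin P\,\Pi_J$. By Theorem \ref{separable} we can choose $\Gamma_1$ disjoint from all these sets $P\,\Pi_J$, and (iii) follows.

By residual finiteness we may also assume that non-trivial elements of $\Gamma_1$ move every vertex of $\cX$ by more than $k$, and every point of $\bbh^D$ by more than $2R$.

\smallskip
\emph{Step 3: words.} Let $n_1$ be the number of colors. Say that two colors cross, or are linked, if they have representatives that cross, or are linked. Let $W$ be the right-angled Coxeter group generated by the colors, in which two different generators commute exactly when they cross.

Reading the colors along a path from $x$ to $y$ gives an element $\omega(x,y)\in W$. It does not depend on the path, because $\cX$ is simply connected and its squares give commutators. It is invariant under $\Gamma_1$. For a color $\mathfrak c$, let $\beta_{\mathfrak c}:W\to W$ be the homomorphism that kills the generators linked with $\mathfrak c$ and fixes the others.

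Let $H,Y$ be as in (c), and let $\mathfrak c$ be the color of $H$. We claim that
\begin{equation}\label{nontrivial}
\beta_{\mathfrak c}(\omega(x,y))\ne1\quad\text{for vertices } x,y\in\pi(Y)\text{ with }\dist(x,y)>k.
\end{equation}
Read the word along a geodesic from $x$ to $y$, and delete the letters linked with $\mathfrak c$. Every hyperplane met by this geodesic is crossed by $Y$. By (iii), the deleted ones lie in fewer than $k$ orbits of $\Gamma'$. So by (i), among any $k$ of these hyperplanes that are within $\rho$ of each other, at least one survives. In particular the remaining word is not empty.

Suppose that two surviving hyperplanes $J\ne J'$ have the same color. Then $\dist(J,J')>\rho$ by (i). Apply $(*)$ to the part of the geodesic between them. We find a surviving hyperplane in between that is within $\rho$ of $J$ and does not cross $J$. By (i) and (ii), its color does not commute with the color of $J$. Thus any two equal letters of the remaining word are separated by a letter that does not commute with them. By Tits' solution of the word problem \cite{Da}, the word is reduced. This proves \eqref{nontrivial}.

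\smallskip
\emph{Step 4: reduction mod $q$.} The Tits representation embeds $W$ in $GL(n_1,\bbz)$, with each generator of $\ell^1$ operator norm at most $3$ \cite{Da}. Let the integer $l$ bound the lengths of the $\pi$-images of edges, and put $q=3^{ls}+2$. Fix a vertex $x_*\in\cX$. For a hyperplane $J$ of color $\mathfrak c$ define
$$\name(J)=\big(\mathfrak c,\ \beta_{\mathfrak c}(\omega(x_*,x))\bmod q\big),\qquad x\in J.$$
This does not depend on $x$, since a path in $J$ crosses only hyperplanes linked with $J$. The map $\gamma\mapsto\omega(x_*,\gamma x_*)$ is a homomorphism $\Gamma_1\to W$. Let $\Gamma_2$ be the common kernel of its compositions with the maps $\beta_{\mathfrak c}\bmod q$. Then $\Gamma_2$ preserves names, and it has index at most $q^{n_1^3}\le C^s$.

Property (a) follows from the definition and from (i), since $\rho\ge L$. If a tree $Y$ crosses a hyperplane of color $\mathfrak c$, then $\beta_{\mathfrak c}$ kills every letter read along $\pi(Y)$. So all hyperplanes of that color crossed by $Y$ have the same name, which gives (b).

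For (c), let $y$ be the vertex in question. By \eqref{nontrivial}, $\beta_{\mathfrak c}(\omega(\pi y,\gamma\pi y))$ is a non-trivial element of word length at most $ls$. Its entries have absolute value at most $3^{ls}$, so it is non-trivial mod $q$. For $x\in H$ the element $\omega(x,\gamma x)$ is conjugate to $\omega(\pi y,\gamma\pi y)$. Since $\omega(x_*,\gamma x)=\omega(x_*,x)\,\omega(x,\gamma x)$, the names of $H$ and $\gamma H$ differ.
\end{proof}

\section{Random abelian covers}

\subsection{The construction}

Call the $\Gamma_1$-orbit of a short bridge its \emph{type}, and let $T$ be the number of types. A vertex of $\cF$ is the left end of at most one bridge of each type, and the same holds for right ends. Recall that $p$ is the degree of $\cF$. Fix positive constants $\theta,\kappa,\vare$ with
$$\theta=\frac1{8T},\qquad 2p^2\kappa^\theta=\frac14,\qquad\vare=2^{-n_1-1}\kappa .$$

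Let $m$ be large, and put $A=\bbz_2^m$ and $\Delta=\lceil2(m+1)/\vare^2\rceil$. There are $\tau_1,\dots,\tau_\Delta\in A$ such that
\begin{equation}\label{bias}
\Big|\sum_i\psi(\tau_i)\Big|\le\vare\Delta\quad\text{for every non-trivial character }\psi\text{ of }A.
\end{equation}
Random elements work, by Hoeffding's inequality and a union bound (cf.\ \cite{AR}). Put
$$N=(\Delta+1)^{L+1},\qquad t=\lceil t_0\log_2N\rceil,\qquad s=4t+1,$$
and apply Proposition \ref{names} with this $s$. Since $s=O(\log m)$, we have $[\Gamma:\Gamma_2]\le m^C$.

Give each name an independent uniform \emph{label} in $\{1,\dots,\Delta\}$, and write $i(J)$ for the label of the name of $J$. Define the \emph{height} of a vertex $x\in\cX$ by
$$h(x)=\sum_{J\text{ separating }x_*\text{ from }x}\tau_{i(J)}\in A,$$
and put $h(v)=h(\pi v)$ for vertices of $\cF$. For $\gamma\in\Gamma_2$ we have $h(\gamma x)=h(\gamma x_*)+h(x)$. So $\gamma\mapsto h(\gamma x_*)$ is a homomorphism $\Gamma_2\to A$. Let $\Gamma_3$ be its kernel, and let
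$$M=\Gamma_3\backslash\bbh^D.$$
Then $\inj(M)>R$, the height is well defined on $\cF_M$, and
\begin{equation}\label{volume}
\Vol M\le m^C2^m.
\end{equation}
By Proposition \ref{names}(b), $h$ takes at most $2^{n_1}$ values on each tree.

For a short bridge $b=(v,v',H)$ put $i(b)=i(H)$. Let $u(b)$ be the sum of $\tau_{i(J)}$ over the other hyperplanes $J$ that separate $\pi v$ from $\pi v'$. Then
\begin{equation}\label{step}
h(v')=h(v)+u(b)+\tau_{i(b)}.
\end{equation}
The element $u(b)$ lies in the set $A_L$ of sums of at most $L$ of the $\tau_i$, and $|A_L|\le(\Delta+1)^L$.

\subsection{Labels cannot be predicted}

A \emph{guess} is a function $\Phi$ that assigns to each $u\in A_L$ a set of at most $\kappa\Delta$ labels. It \emph{predicts} the bridge $b$ if $i(b)\in\Phi(u(b))$.

\begin{lemma}\label{labels}
With probability tending to $1$ as $m\to\infty$, the following holds. Let $Y_0\subset\cF$ be any connected subgraph with $j\ge N$ vertices and diameter at most $s$. Then, for every type, every guess predicts fewer than $\theta j$ of the bridges of that type with left end in $Y_0$. The same holds for right ends.
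\end{lemma}

\begin{proof}
Fix $Y_0$, the type, the side and the guess. There are at most $j$ bridges $b=(v,v',H)$ to consider. Their hyperplanes $H$ all have one color, and they have distinct names by Proposition \ref{names}(c). By Proposition \ref{names}(a), the values $u(b)$ depend only on the labels of names of other colors. Conditional on those labels, the bridges are predicted independently, each with probability at most $\kappa$. So the probability that at least $\theta j$ of them are predicted is at most $2^j\kappa^{\theta j}$.

There are at most $2^{\Delta|A_L|}\le2^N$ guesses. The event in question depends only on the $\Gamma_2$-orbit of $Y_0$. A subtree with $j$ vertices can be traversed in fewer than $2j$ steps, so there are at most $m^Cp^{2j}$ such orbits. The total probability of failure is at most
$$2T\,m^C\,2^N\sum_{j\ge N}(2p^2\kappa^\theta)^j\le4T\,m^C\,2^{-N}.$$
This tends to $0$, since $N\ge m$.
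\end{proof}

\subsection{The systolic bound}

\begin{proof}[Proof of Theorem \ref{full}]
For each large $m$ fix labels as in Lemma \ref{labels}, and let $M$ be the resulting cover. Let $Z\subset M$ be $R$-full, and let $\cG$ be given by Proposition \ref{branch}. We will show that $|\cG|>\vare2^m$.

Suppose not. Then the set $S\subset A$ of heights of vertices of $\cG$ has $|S|\le\vare2^m$. For $u\in A_L$ form a bipartite multigraph on a left and a right copy of $S$. It has an edge labelled $i$ from $g$ to $g+u+\tau_i$ whenever both lie in $S$. By \eqref{bias} and Parseval's identity, the number of edges between subsets $S_1$ and $S_2$ of the two sides is at most
$$\frac{\Delta|S_1||S_2|}{2^m}+\vare\Delta\sqrt{|S_1||S_2|}\le\vare\Delta\,(|S_1|+|S_2|).$$
So every non-empty subgraph has a vertex of degree at most $2\vare\Delta$. Remove such vertices one at a time, and charge each edge to the endpoint that is removed first. For each $u$, every vertex is then charged with at most $2\vare\Delta$ edges.

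By Proposition \ref{bridges}, there are at least $2\theta|\cG|$ bridges in $M$ of a single type with both ends in $\cG$. By \eqref{step}, each such bridge $b$ determines an edge labelled $i(b)$ in the multigraph for $u(b)$. For at least $\theta|\cG|$ of the bridges, this edge is charged to the same side. The two sides are treated alike, so suppose it is the left. Mark the left ends of these bridges. They are distinct vertices of $\cG$.

A component of $\cF_M$ that contains a marked vertex has girth greater than $s=4t+1$. This follows from Proposition \ref{names}(c), because $\Gamma_3$ preserves names. In each component of $\cG$ with a marked vertex, choose a maximal set of centers at pairwise graph distances greater than $2t$. Assign each vertex to its nearest center, breaking ties by a fixed order.

This divides those components into connected pieces. Each piece lies in the ball of radius $2t$ about its center, so it lifts isomorphically to a subtree of $\cF$ of diameter at most $s$. Each piece also contains the ball of radius $t$ in $\cG$ about its center. Since $\cG$ is $t_0$-branching, the piece has at least $2^{t/t_0}\ge N$ vertices. In some piece a proportion at least $\theta$ of the vertices is marked. Let $Y_0$ be a lift of that piece.

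At most $2^{n_1}$ heights occur on $Y_0$. Let $\Phi(u)$ be the set of labels of the edges charged to the left copies of these heights in the multigraph for $u$. Then $|\Phi(u)|\le2^{n_1+1}\vare\Delta=\kappa\Delta$, so $\Phi$ is a guess. It predicts the bridge at every marked vertex of $Y_0$. This contradicts Lemma \ref{labels}.

We conclude that $\|Z\|\ge|\cG|/C_1\ge c\,2^m$ for every $R$-full set $Z$. The manifold $M$ is itself $R$-full, so $V=\Vol M\ge c\,2^m$. Thus $V\to\infty$ and $m\le C\log V$. Together with \eqref{volume}, this gives $\|Z\|\ge V/(\log V)^C$.
\end{proof}

\begin{remark}
The assumption $D\le4$ entered the proof of Theorem \ref{full} only through Lemma \ref{free}. Arithmeticity was used only to obtain the cube complex. So Theorems \ref{codes} and \ref{systole} hold for every closed cubulated hyperbolic $4$-manifold.
\end{remark}

\begin{remark}
We have not shown that the codes are good, and the proof gives no explicit value for the exponent $C$. The logarithm appears because $\bbz_2^m$ needs at least $m$ generators, which forces the base to grow with $m$. We use an abelian group because the elements attached to crossing hyperplanes must commute. Whether the $2$-systole of a hyperbolic $4$-manifold can be proportional to its volume remains open.
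\end{remark}

\end{document}
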